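\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{{\mathcal E}nd}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\CC}{\mathbb{C}}
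\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ffi}{\varphi}

\begin{document}
\title[$k$-Buchsbaum vector bundles]{$k$-Buchsbaum vector bundles and their splitting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper studies vector bundles of low rank on $\PP^n$ whose intermediate cohomology is annihilated by the $k$-th power of the irrelevant ideal. We prove that such a bundle of rank $r$ is a direct sum of line bundles if $k\le \sqrt n/(18r^5\log n)$. Thus, for any fixed $r$ and $k$, the splitting predicted by Hartshorne holds in all large dimensions. No hypothesis is made on the Chern classes, the stability or the characteristic.

The main step is a superlinear bound for the first Chern class: a globally generated bundle of rank $r$ on $\PP^n$ which does not split has $c_1\ge n^{3/2}/(24r^3\log n)$. It comes from comparing the Chern roots of the bundle with its Harder-Narasimhan slopes, and from a Babylonian tower theorem which is linear in the second Chern class.

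As an application, for every $k$ the smooth complex $k$-Buchsbaum subvarieties of codimension two and large dimension are complete intersections, whatever their degree.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A natural measure for the complexity of a vector bundle on $\PP^n$ is its intermediate cohomology. By a theorem of Horrocks \cite{Horrocks} this cohomology vanishes exactly if the bundle splits, i.e.\ is a direct sum of line bundles. In general it has finite length. Hence it is annihilated by some power of the irrelevant ideal $\fm$, and the exponent sorts all bundles into an increasing sequence of classes.

\begin{definition}
A vector bundle $\cE$ on $\PP^n$ is {\it $k$-Buchsbaum} if $\fm^k\cdot H^i_*(\cE)=0$ for $0<i<n$.
\end{definition}

Migliore, Nagel and Peterson \cite[Section 6]{MNP} use Buchsbaum-Rim sheaves to produce $k$-Buchsbaum bundles of rank $n$ for every $k$, as well as bundles of rank $n-1$ for odd $n$. They also point to the problem of extending the theory of arithmetically Buchsbaum schemes to $k$-Buchsbaum schemes. On the other hand, one expects since Hartshorne \cite{Hartshorne} that every bundle splits if its rank is small compared with $n$.

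The aim of this paper is to prove the expected splitting within each of the classes above. We show that a $k$-Buchsbaum bundle of rank $r$ splits once $n$ exceeds an explicit bound which grows polynomially in $r$ and $k$. Hartshorne's conjecture itself asks for a bound independent of $k$ and is not settled here.

Let us describe the closest earlier work. For rank two and small values of $k$ there are classification and splitting results by Ellia and Sarti \cite{ES}, Mohan Kumar and Rao \cite{KR}, Jardim and Marchesi \cite{JM}, and Ellia and Gruson \cite{EG}. In higher rank, Miyazaki \cite{Miyazaki} studies $1$-Buchsbaum bundles with few cohomology modules. The criteria of Evans and Griffith \cite{EvG} and of Mohan Kumar, Peterson and Rao \cite{KPR} apply in higher rank, too, but they require certain cohomology modules to be zero. Finally, there are the Babylonian tower theorems of Barth and Van de Ven \cite{BVdV}, Tyurin \cite{Tyurin} and Sato \cite{Sato}, with effective versions in \cite{Flenner}, \cite{CT} and \cite{Coanda}. They bound $n$ in terms of the restriction of the bundle to a fixed linear subspace. They do not apply directly to our problem because the $k$-Buchsbaum property need not pass to a hyperplane with the same $k$. We know of no earlier result which covers all $k$.

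After the preliminaries, section three establishes the tower theorem we need. If $\cE$ has splitting type $(a_1,\ldots,a_r)$ on a line $L$, we call
$$
\delta(\cE,L)=c_2(\cE)-\sum_{i<j}a_ia_j
$$
the {\it defect} of $\cE$ along $L$.

\begin{theorem}
If a bundle $\cE$ of rank $r$ on $\PP^n$ does not split, then $n-1\le 2r\,\delta(\cE,L)$ for every line $L$.
\end{theorem}

What matters is that this bound does not involve the differences $a_i-a_j$. Null correlation bundles show that it is sharp up to the factor $2$.

In section four we bound the defect from above. Call a bundle {\it semipositive} if it is globally generated, or if it is nef and the characteristic is zero. A semipositive bundle of small rank on a large projective space satisfies a great many numerical inequalities. We deduce from them that its Chern roots are nearly real and that no quotient sheaf has degree much smaller than these roots predict. Together with the tower theorem this gives the main result of that section.

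\begin{theorem}
Let $\cE$ be a semipositive bundle of rank $r$ on $\PP^n$ which does not split. Then we have:
\begin{itemize}
\item[(a)] $\displaystyle c_1(\cE)\ge \frac{n^{3/2}}{24\,r^3\log n}$.
\item[(b)] If $\cE$ is semistable and $n\ge 100r^2$, then $\displaystyle c_1(\cE)>\frac{n^2}{120\,r^2}$.
\end{itemize}
\end{theorem}

Section five returns to cohomology. We show that a non-split $k$-Buchsbaum bundle gives rise to a non-split globally generated bundle with $c_1\le r^2kn$. This estimate is linear in $n$. It is of use for all $k$ only because the exponents of $n$ in the last theorem are greater than one. Our main theorem follows.

\begin{theorem}
Let $\cE$ be a $k$-Buchsbaum bundle of rank $r$ on $\PP^n$, over an algebraically closed field of any characteristic. Then $\cE$ splits in each of the following cases:
\begin{itemize}
\item[(a)] $\displaystyle k\le\frac{\sqrt n}{18\,r^5\log n}$;
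\item[(b)] $\cE$ is semistable, $n\ge 100r^2$ and $\displaystyle k\le\frac{n}{120\,r^3}$.
\end{itemize}
\end{theorem}

We have not tried to optimize the constants, and the theorem says something new only if $n$ is large. The last section applies the results to $k$-Buchsbaum schemes, to Castelnuovo-Mumford regularity and to matrices of constant rank.

\section{Preliminaries}

Throughout, $K$ is an algebraically closed field, $n\ge 2$, and $\fm$ is the irrelevant maximal ideal of the coordinate ring of $\PP^n=\PP^n_K$. We write $H^i_*(\cF)=\bigoplus_{j\in\ZZ}H^i(\cF(j))$ and denote the hyperplane class by $h$. Chern classes on $\PP^n$ are regarded as integers, and $2\ch_2=c_1^2-2c_2$. Logarithms are natural. A bundle on $\PP^n$ splits if its restriction to one plane splits (\cite{Horrocks}; cf.\ \cite{OSS}, Theorem I.2.3.2).
\bigskip

\noindent {\it Chern roots and slopes}
\medskip

Let $\cE$ be a bundle of rank $r\le n$. Its {\it Chern roots} are the complex numbers $\beta_1,\ldots,\beta_r$ defined by
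$$
\sum_i c_i(\cE)z^i=\prod_i(1+\beta_iz).
$$
Thus $2\ch_2(\cE)=\sum\beta_i^2$. For a linear subspace $\PP^v\subset\PP^n$ the Riemann-Roch theorem reads
\begin{equation}\label{RR}
\chi(\cE(j)|_{\PP^v})=\sum_{i=1}^r\binom{\beta_i+j+v}{v}.
\end{equation}

Semistability always refers to the slope $c_1/\mathrm{rank}$. Let $\cE$ be a torsion-free sheaf of rank $r$. We list the slope of each Harder-Narasimhan factor of $\cE$ as many times as its rank indicates. The resulting numbers $\sigma_1\le\cdots\le\sigma_r$ are called the {\it slopes} of $\cE$. A non-zero map $\cE\to\cO(d)$ can exist only if $d\ge\sigma_1$, and a non-zero map $\cO(d)\to\cE$ only if $d\le\sigma_r$. Whenever $\sigma_\rho<\sigma_{\rho+1}$ there is an exact sequence of torsion-free sheaves
\begin{equation}\label{HN}
0\to\cE'\to\cE\to\cQ\to0
\end{equation}
where $\cQ$ has slopes $\sigma_1,\ldots,\sigma_\rho$ and $\cE'$ has slopes $\sigma_{\rho+1},\ldots,\sigma_r$. We put
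$$
D(\cE)=\sum_{i=1}^r\sigma_i^2-2\ch_2(\cE).
$$
This is the sum of the numbers $D(\cF)$ over the Harder-Narasimhan factors $\cF$ of $\cE$.
\bigskip

\noindent {\it Positivity}
\medskip

A bundle on a projective variety is {\it semipositive} if it is globally generated, or if it is nef and $K$ has characteristic zero. Pull-backs and quotient bundles of semipositive bundles are semipositive, and their determinants are nef. Schur classes of semipositive bundles have non-negative degree on every subvariety of the appropriate dimension (\cite{Fulton}, Example 12.1.7, and \cite{Lazarsfeld}, Theorem 8.2.1).

By the Littlewood-Richardson rule, a monomial $c_I=c_{i_1}\cdots c_{i_l}$ of degree $|I|=i_1+\cdots+i_l$ and the difference $c_1^{|I|}-c_I$ are non-negative combinations of Schur classes. Since nef classes are limits of ample ones, we obtain the following.

\begin{lemma}\label{positivity}
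Let $\cG$ be a semipositive bundle and $h$ a nef divisor class on a projective variety of dimension $n$. If $|I|\le n$, then
$$
0\le c_I(\cG)\,h^{n-|I|}\le c_1(\cG)^{|I|}h^{n-|I|}.
$$
\end{lemma}

We will also use a theorem of Schoenberg \cite{Schoenberg}.

\begin{proposition}\label{schoenberg}
Let $c_0=1,c_1,\ldots,c_r$ be real numbers and put $c_i=0$ for all other $i\in\ZZ$. Suppose that all minors of order at most $m$ of the matrix $(c_{j-i})$ are non-negative. Then $\sum c_iz^i$ has no zero with $|\arg z|<\pi m/(m+r-1)$.
\end{proposition}

\section{The defect of a vector bundle}

\begin{definition}
Let $\cE$ be a bundle on $\PP^n$ and let $L$ be a line with $\cE|_L\cong\bigoplus_{i=1}^r\cO_L(a_i)$. The {\it defect} of $\cE$ along $L$ is
$$
\delta(\cE,L)=c_2(\cE)-\sum_{i<j}a_ia_j=\tfrac12\sum_ia_i^2-\ch_2(\cE).
$$
\end{definition}

It is known that the defect is positive unless $\cE$ splits (cf.\ \cite{EF}, \cite{BR}). We show that it has to grow with $n$. As in \cite{CT}, we search for a linear subspace on which $\cE$ is a trivial extension of its restriction to a smaller one. The number $2r\delta$ below is familiar as the dimension of the space of framed instantons \cite{Donaldson}, which corresponds to the case where all $a_i$ are zero.

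\begin{theorem}\label{tower}
Let $\cE$ be a bundle of rank $r$ on $\PP^n$ which does not split. Then every line $L$ satisfies
$$
n-1\le 2r\,\delta(\cE,L).
$$
\end{theorem}

\begin{proof}
Put $\delta=\delta(\cE,L)$ and assume $n-1>2r\delta$. We will find a plane through $L$ on which $\cE$ splits.

Let $W=K^{n-1}$ and choose coordinates such that $L$ consists of the points $(x:y:0)$ with $0\in W$. We identify $L$ with the line $z=0$ in $\PP^2$. For $0\ne w\in W$ let $\cE_w$ be the pull-back of $\cE$ under
$$
\PP^2\to\PP^n,\qquad (x:y:z)\mapsto(x:y:zw).
$$
Put $\cF=\bigoplus\cO_{\PP^2}(a_i)$, fix an isomorphism $\cF|_L\cong\cE|_L$, and let $\cA=\End(\cF|_L)$. Near $L$ the formula above also makes sense for $w=0$, and there it gives $\cE_0=\cF$. So on the thickened line $L_m=\{z^m=0\}$ we have a family of bundles $\cE_w|_{L_m}$ parametrized by all of $W$. They all agree on $L$. We call a morphism between two of them {\it framed} if it is the identity on $L$. A framed morphism defined on all of $\PP^2$ is an isomorphism, because its determinant is a non-zero constant.

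The planes through $L$ form a projective family. Hence, by Serre duality and Serre vanishing, we can fix $m$ such that
\begin{equation}\label{largem}
\Hom(\cE_w,\cE_w(-m))=0=\Ext^1(\cF,\cE_w(-m))\quad\mbox{for all } w\ne0.
\end{equation}
By the second equality it suffices to find $w\neq0$ and a framed isomorphism $\cF|_{L_m}\cong\cE_w|_{L_m}$.

{\it Step 1: Normal forms.} Cover $L_m$ by the affine open sets $U_0=\{x\ne0\}$ and $U_1=\{y\ne0\}$. By a trivialization of $\cE_w|_{L_m}$ we mean a pair of framed isomorphisms with $\cF$, one over each of these sets. Its transition function has the form
$$
g=1+\sum_{0<i<m}g_iz^i,\qquad g_i\in\Gamma(U_0\cap U_1,\cA(-i)).
$$
Choose a complement $C_i\cong H^1(\cA(-i))$ of the space of \v{C}ech coboundaries in $\Gamma(U_0\cap U_1,\cA(-i))$. We say that the trivialization is {\it normal} if $g_i\in C_i$ for all $i$.

Changing the two isomorphisms by $1+\gamma_0z^i$ and $1+\gamma_1z^i$ adds the coboundary $\gamma_1-\gamma_0$ to $g_i$ and leaves $g_1,\ldots,g_{i-1}$ unchanged. Thus a trivialization can be made normal order by order, with $(\gamma_0,\gamma_1)$ depending linearly on $g_i$. Since $U_0\times W$ and $U_1\times W$ are affine, the whole family has a trivialization, and we may take it to be the identity for $w=0$. Making it normal we get a morphism
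$$
f:W\to C=\prod_{0<i<m}C_i\qquad\mbox{with } f(0)=0.
$$
It is enough to show that $f^{-1}(0)$ has positive dimension.

{\it Step 2: The normal forms of one bundle.} Fix $w\ne0$ and put
$$
e_j=h^j(\PP^2,\End(\cE_w)(-1)),\qquad u=\sum_{0<i<m}h^0(\cA(-i)).
$$
Any trivialization of $\cE_w|_{L_m}$ arises from a given one by changes as in Step 1 for $i=1,\ldots,m-1$. For the result to be normal, $\gamma_1-\gamma_0$ has to take at each order a value determined by the earlier choices. The remaining freedom is an element of $H^0(\cA(-i))$. Hence the normal trivializations form an affine space of dimension $u$, and the transition function defines a morphism from this space to $C$. Let $C_w$ be its image.

The framed automorphisms of $\cE_w$ form a group $1+z\Hom(\cE_w,\cE_w(-1))$ of dimension $e_0$. It acts on the normal trivializations without changing the transition functions, and the action is free by \eqref{largem}. Therefore
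$$
\dim C_w\le u-e_0.
$$

{\it Step 3: Planes with isomorphic restrictions.} For $w'$ in an affine neighbourhood of $w$, the groups $\Ext^j(\cE_w,\cE_{w'}(-1))$ are computed by the fibres of a complex of free modules $P^0\to P^1\to P^2$. We may assume that its differentials vanish at $w$, so that $P^1$ has rank $e_1$. The obstruction to extending the identity of $\cE|_L$ to a morphism $\cE_w\to\cE_{w'}$ is represented by a cocycle in $P^1$. This cocycle vanishes at $w$. Its zero locus $T$ has dimension at least $n-1-e_1$ at $w$, and for $w'\in T$ there is a framed isomorphism $\cE_w\cong\cE_{w'}$. Hence $f(T)\subset C_w$. It follows that the fibre of $f$ through $w$ has dimension at least
$$
n-1-(e_1+u-e_0)
$$
at $w$.

{\it Step 4: The count.} Filtering by the order of vanishing along $L$ and using Serre duality, we get
$$
e_2=h^0(\End(\cE_w)(-2))\le\sum_{i\ge2}h^0(\cA(-i))=h^2(\End(\cF)(-1)).
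$$
Moreover, $u\le h^0(\End(\cF)(-1))$ and $h^1(\End(\cF)(-1))=0$. Thus
\begin{align*}
e_1+u-e_0&=u+e_2-\chi(\End(\cE_w)(-1))\\
&\le\chi(\End(\cF)(-1))-\chi(\End(\cE_w)(-1))=2r\delta.
\end{align*}
The last equality holds by Riemann-Roch, since $\cE_w$ and $\cF$ have the same rank and first Chern class and $\ch_2(\cF)-\ch_2(\cE_w)=\delta$.

So the fibre dimension of $f$ is positive at every $w\ne0$. By upper semicontinuity it is positive at $0$, too.
\end{proof}

\begin{example}
The tangent bundle of $\PP^n$ has defect $1$ along every line. A null correlation bundle has rank $n-1$ and defect $1$ along a general line. Hence the factor $2$ in Theorem \ref{tower} cannot be replaced by a number smaller than $1$.
\end{example}

Next we pass from splitting types to slopes. The argument adapts Langer's proof of his restriction inequality (\cite{Langer}, Theorem 3.1) to the lines through a point. We give it in full because we need to go from $\PP^n$ to a line in a single step.

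\begin{lemma}\label{general-line}
Let $\cE$ be a bundle on $\PP^n$ and let $L$ be a general line. Then $\delta(\cE,L)\le D(\cE)$.
\end{lemma}

\begin{proof}
First let $\cF$ be a semistable torsion-free sheaf of rank $\rho$ and slope $\mu$, with splitting type $(b_1,\ldots,b_\rho)$ on a general line. We claim
\begin{equation}\label{semistable-line}
\sum b_i^2+2\ch_2(\cF)\le2\rho\mu^2.
\end{equation}

Blow up a general point of $\PP^n$. The result is a $\PP^1$-bundle over $\PP^{n-1}$, and we denote by $f$ the pull-back of the hyperplane class of $\PP^{n-1}$. The Harder-Narasimhan filtration on the generic fibre extends to a filtration of the pull-back of $\cF$ with torsion-free factors $\cG_1,\cG_2,\ldots$, beginning with the subsheaf $\cG_1$. On a general fibre $\cG_j$ is isomorphic to $\cO(d_j)^{\rho_j}$, where $d_1>d_2>\cdots$ are the distinct values among the $b_i$. We can write
$$
c_1(\cG_j)=\rho_j\bigl(d_jh+(\mu_j-d_j)f\bigr),
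$$
where $\mu_j$ is the slope of the corresponding subquotient of $\cF$ on $\PP^n$.

Let $S$ be the ruled surface over a general line of $\PP^{n-1}$. On $S$ we have $h^2=hf=1$ and $f^2=0$, and the filtration restricts to one with torsion-free factors. The sheaf $\cG_j(-(d_j+1)h)|_S$ has no cohomology on a general fibre. So its direct image on the line is zero and its first higher direct image has finite length. Therefore its Euler characteristic is at most zero. By Riemann-Roch this Euler characteristic equals $\ch_2(\cG_j(-d_jh)|_S)$. Twisting back and summing over $j$ we obtain
$$
2\ch_2(\cF)\le\sum_j\rho_j(2d_j\mu_j-d_j^2).
$$
Since $\cF$ is semistable, the partial sums $\sum_{j\le l}\rho_j(\mu_j-\mu)$ are at most zero, and the last one vanishes. The $d_j$ decrease, so summation by parts gives
$$
\sum_j\rho_jd_j\mu_j\le\mu\sum_j\rho_jd_j=\rho\mu^2.
$$
This proves \eqref{semistable-line}. Equivalently, $\frac12\sum b_i^2-\ch_2(\cF)\le D(\cF)$.

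Now $\cE|_L$ is an iterated extension of the restrictions of the Harder-Narasimhan factors of $\cE$. Hence its splitting type is dominated by that of their direct sum, and its sum of squares is not larger. Adding the inequalities for the factors proves the assertion.
\end{proof}

\begin{corollary}\label{D-large}
If a bundle $\cE$ of rank $r$ on $\PP^n$ does not split, then $D(\cE)\ge(n-1)/(2r)$.
\end{corollary}

\section{The Chern roots of a semipositive bundle}

The goal of this section is an upper bound for $D(\cE)$. Until Theorem \ref{c1-bound} we assume that $\cE$ is a semipositive bundle of rank $r\ge2$ on $\PP^n$ with
$$
n\ge4r^2\qquad\mbox{and}\qquad t=c_1(\cE)>0.
$$
We write its Chern roots as $\beta_i=x_i+\sqrt{-1}\,y_i$ with $x_1\le\cdots\le x_r$, and we put
$$
\eps=\frac{6r^2t\log n}{n}.
$$

We begin by showing that the roots are nearly real. In rank two such an estimate follows from the positivity of the Segre classes, an idea used by Holme and Schneider \cite{HS}.

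\begin{lemma}\label{nearly-real}
For all $i$ we have $x_i\ge0$ and $|y_i|\le4r^2x_i/n$. In particular,
$$
\sum|\beta_i|\le\sqrt2\,t\qquad\mbox{and}\qquad\sum y_i^2\le16r^4t^2/n^2.
$$
\end{lemma}

\begin{proof}
Let $m=\lfloor n/r\rfloor$. By the Jacobi-Trudi formula, a non-zero minor of order at most $m$ of $(c_{j-i}(\cE))$ is a skew Schur polynomial in the Chern roots, of degree at most $mr\le n$. It is a non-negative combination of Schur classes of $\cE$, hence non-negative. The zeros of $\sum c_i(\cE)z^i$ are the numbers $-1/\beta_i$ with $\beta_i\neq0$. For these roots Proposition \ref{schoenberg} gives
$$
|\arg\beta_i|\le\frac{\pi(r-1)}{m+r-1}\le\frac{\pi r^2}{n}\le\frac\pi4.
$$
The claims follow because $\tan\theta\le4\theta/\pi$ on $[0,\pi/4]$ and $\sum x_i=t$.
\end{proof}

A quotient of rank $\rho$ of a split bundle has degree at least the sum of the $\rho$ smallest Chern roots. The next result says that this remains true for $\cE$ up to a small error. The error becomes smaller still when the next root is far away, and this refinement is what allows us to treat very unstable bundles.

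\begin{proposition}\label{quotients}
Let $\cQ$ be a torsion-free quotient of $\cE$ of rank $\rho$, $0<\rho<r$. Put
$$
q=c_1(\cQ),\qquad s=x_1+\cdots+x_\rho,\qquad g=x_{\rho+1}-x_\rho.
$$
Then $s-q\le\eps$ and $(s-q)\,g\le\eps^2$.
\end{proposition}

\begin{proof}
Observe that $0\le s\le s+g\le t$. If $s-q\le t/n^2$ both claims are clear. So we assume $s-q>t/n^2$ and will show that $s-q\le\eps$ and $g<\eps$. The idea, borrowed from Tur\'an's power sum method \cite{Turan}, is to recover the first terms of a recurrent sequence from distant terms.

{\it Step 1: A linear functional.} The quotient $\cQ$ defines a rational section of the Grassmann bundle of $\cE$. Let $Y$ be the closure of its image. Then $\pi:Y\to\PP^n$ is birational, and the universal quotient restricts to a semipositive bundle $\cG$ of rank $\rho$ on $Y$. The map $\wedge^\rho\cE\to\det\cQ=\cO(q)$ induces a map $\det\cG\to\pi^*\cO(q)$, which is an isomorphism over the complement of a subset of codimension at least two in $\PP^n$. Thus $qh-c_1(\cG)$ is effective and $c_1(\cG)h^{n-1}=q$. As $h$ and $c_1(\cG)$ are nef, it follows that $q\ge0$ and $c_1(\cG)^jh^{n-j}\le q^j$ for $j\le n$.

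Give the variable $c_i$ of the polynomial ring $\CC[c_1,\ldots,c_\rho]$ degree $i$. On the polynomials of degree at most $n$ we define a linear functional $\ell$ by $\ell(c_I)=c_I(\cG)h^{n-|I|}$. Lemma \ref{positivity} provides
\begin{equation}\label{ell}
\ell(1)=1,\qquad\ell(c_1)=q,\qquad0\le\ell(c_I)\le q^{|I|}.
\end{equation}

Put $u(z)=z^\rho-c_1z^{\rho-1}+\cdots+(-1)^\rho c_\rho$. For $\alpha\in\CC^r$ let $\fa_\alpha$ be the ideal generated by the $\rho$ coefficients $R_j$ of the remainder of $\prod(z-\alpha_i)$ upon division by $u(z)$. If the $\alpha_i$ are viewed as variables of degree one, the $R_j$ are homogeneous of degrees $r-\rho+1,\ldots,r$. For $\alpha=0$ their only common zero is $u=z^\rho$, so then they form a regular sequence. This has two consequences. First, the algebras $\CC[c_1,\ldots,c_\rho]/\fa_\alpha$ are the fibres of a free $\CC[\alpha]$-module of rank $\binom r\rho$. Second, for fixed $\alpha$ every element of $\fa_\alpha$ of degree at most $n$ can be written as $\sum P_jR_j$ with $\deg P_jR_j\le n$.

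Now take $\alpha=\beta$. The kernel of $\pi^*\cE\to\cG$ is a bundle of rank $r-\rho$. By the Whitney formula the $R_j$, homogenized with $h$ and evaluated at the Chern classes of $\cG$, vanish on $Y$. Hence
\begin{equation}\label{kills}
\ell(P)=0\quad\mbox{for all } P\in\fa_\beta\mbox{ with }\deg P\le n.
\end{equation}

{\it Step 2: Interpolation.} Let $S$ run through the subsets of $\{1,\ldots,r\}$ with $\rho$ elements and write $\alpha_S=\sum_{i\in S}\alpha_i$. Let $\Omega\subset\CC^r$ be the open set on which all $\alpha_S$ have positive real part. It contains $\beta$ because $s>0$. Put $d=\rho(r-\rho)$ and $m=\lceil n/2\rceil$. Then $r/2\le d\le r^2/4$ and $m+d\le n$.

For a polynomial $\psi(z)$ of degree at most one consider the Lagrange-Sylvester sum
$$
\Phi_\alpha=\sum_S\frac{\psi(\alpha_S)}{\alpha_S^m}\cdot
\frac{\prod_{j\notin S}u(\alpha_j)}{\prod_{i\in S,\,j\notin S}(\alpha_j-\alpha_i)}.
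$$
This is a polynomial of degree at most $d$ in $c_1,\ldots,c_\rho$. Its coefficients are symmetric in $\alpha\in\Omega$ and have at most simple poles along the hyperplanes $\alpha_i=\alpha_j$. Therefore they are holomorphic on $\Omega$.

If the $\alpha_i$ are distinct, $\fa_\alpha$ is the ideal of the $\binom r\rho$ points $u=\prod_{i\in S}(z-\alpha_i)$. At such a point we have $c_1=\alpha_S$ and $\Phi_\alpha=\psi(\alpha_S)/\alpha_S^m$. Thus $c_1^m\Phi_\alpha-\psi(c_1)\in\fa_\alpha$. By freeness and continuity this holds for all $\alpha\in\Omega$. Using \eqref{ell} and \eqref{kills} we see that the holomorphic function $G(\alpha)=\ell(c_1^m\Phi_\alpha)$ satisfies
$$
G(\beta)=\psi(q).
$$
We write $G=\sum_SG_S$ according to the definition of $\Phi_\alpha$.

{\it Step 3: An estimate.} Some of the $\beta_i$ may be very close to each other. To avoid small denominators we move along the disc
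$$
\alpha_j=\beta_j+j\zeta\quad(1\le j\le r),\qquad|\zeta|\le\eta=\frac{s}{r^2n}.
$$
On this disc $|\alpha_S-\beta_S|\le s/n$ and $|\alpha_j|\le2t$. In particular, $\alpha\in\Omega$ and
\begin{equation}\label{modulus}
|\alpha_S|^m\ge(1-1/n)^m(\re\beta_S)^m\ge\tfrac13(\re\beta_S)^m.
\end{equation}
For $i<j$ let $\zeta_{ij}$ be the value of $\zeta$ for which $\alpha_i=\alpha_j$. There are fewer than $r^2/2$ of these values. So there is a radius $\eta'\in(0,\eta]$ which differs from every $|\zeta_{ij}|$ by at least $\eta/r^2$. Since $s>t/n^2$ and $r^4\le n^2/16$, we get on the circle $|\zeta|=\eta'$
$$
|\alpha_j-\alpha_i|\ge\frac{s}{r^4n}\ge\frac{16t}{n^5}.
$$
Furthermore, \eqref{ell} and $q\le t$ yield
$$
\Bigl|\ell\Bigl(c_1^m\prod_{j\notin S}u(\alpha_j)\Bigr)\Bigr|
\le q^m\Bigl(\sum_{i=0}^\rho q^i(2t)^{\rho-i}\Bigr)^{r-\rho}\le q^m(4t)^d.
$$
Together with \eqref{modulus} this shows that on the circle
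\begin{equation}\label{term}
|G_S(\alpha)|\le 3\cdot4^{-d}\,n^{5d}\,|\psi(\alpha_S)|\Bigl(\frac{q}{\re\beta_S}\Bigr)^m.
\end{equation}
Note that the number of sets $S$ is at most $2^r\le4^d$.

{\it Step 4: Conclusion.} Take $\psi=1$. Since $\re\beta_S\ge s$ for all $S$, the maximum principle and \eqref{term} give
$$
1=G(\beta)\le3n^{5d}(q/s)^m\le3n^{5r^2/4}\exp\Bigl(-\frac{n(s-q)}{2t}\Bigr).
$$
Because $3\le n^{r^2/4}$, it follows that $s-q\le3r^2t\log n/n\le\eps$.

Finally, suppose $g\ge\eps$. Let $S_0=\{1,\ldots,\rho\}$ and take $\psi(z)=z-\beta_{S_0}$. The differences $\alpha_j-\alpha_i$ with $i\le\rho<j$ have real part at least $g-r\eta>0$ on the whole disc. Thus $G_{S_0}$ is holomorphic on the disc, and it vanishes at $\zeta=0$. We apply the maximum principle to $G-G_{S_0}$. For $S\ne S_0$ we have $\re\beta_S\ge s+g$ and $|\psi(\alpha_S)|\le4t$. Therefore
$$
s-q\le|\psi(q)|\le12t\,n^{5d}\Bigl(\frac{s}{s+g}\Bigr)^m
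\le12t\,n^{5r^2/4}\exp\Bigl(-\frac{ng}{2t}\Bigr)\le12t\,n^{-7r^2/4}.
$$
The right-hand side is smaller than $t/n^2$, a contradiction. Hence $g<\eps$.
\end{proof}

\begin{proposition}\label{D-small}
With the notation above, $D(\cE)\le7r\eps^2$.
\end{proposition}

\begin{proof}
Let $\sigma_1\le\cdots\le\sigma_r$ be the slopes of $\cE$ and put $z_i=\sigma_i-x_i$, so that $\sum z_i=0$. Write $s_\rho=x_1+\cdots+x_\rho$ and $q_\rho=\sigma_1+\cdots+\sigma_\rho$. Summation by parts gives
$$
\sum_i\sigma_iz_i=\sum_{\rho=1}^{r-1}(\sigma_{\rho+1}-\sigma_\rho)(s_\rho-q_\rho).
$$
A term on the right is positive only if $\sigma_\rho<\sigma_{\rho+1}$ and $s_\rho>q_\rho$. In this case $q_\rho$ is the degree of the quotient $\cQ$ in \eqref{HN}. Since
$$
\sigma_{\rho+1}-\sigma_\rho\le x_{\rho+1}-x_\rho+|z_\rho|+|z_{\rho+1}|,
$$
Proposition \ref{quotients} bounds the term by $\eps^2+\eps(|z_\rho|+|z_{\rho+1}|)$. Hence
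$$
\sum\sigma_i^2-\sum x_i^2=2\sum\sigma_iz_i-\sum z_i^2
\le2r\eps^2+\sum\bigl(4\eps|z_i|-z_i^2\bigr)\le6r\eps^2.
$$
Now $2\ch_2(\cE)=\sum x_i^2-\sum y_i^2$, and $\sum y_i^2\le\eps^2$ by Lemma \ref{nearly-real}. The claim follows.
\end{proof}

We drop the standing assumptions and come to the main result of this section.

\begin{theorem}\label{c1-bound}
Let $\cE$ be a semipositive bundle of rank $r$ on $\PP^n$ which does not split. Then we have:
\begin{itemize}
\item[(a)] $\displaystyle c_1(\cE)\ge \frac{n^{3/2}}{24\,r^3\log n}$.
\item[(b)] If $\cE$ is semistable and $n\ge 100r^2$, then $\displaystyle c_1(\cE)>\frac{n^2}{120\,r^2}$.
\end{itemize}
\end{theorem}

\begin{proof}
Clearly $r\ge2$. Put $t=c_1(\cE)$. The splitting type of $\cE$ on any line $L$ is non-negative. Thus Theorem \ref{tower} and Lemma \ref{positivity} give $0<\delta(\cE,L)\le c_2(\cE)\le t^2$, so $t\ge1$.

(a) If $n<4r^2$ the asserted bound is smaller than one. Let $n\ge4r^2$. Then Corollary \ref{D-large} and Proposition \ref{D-small} provide
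$$
n-1\le2rD(\cE)\le14r^2\eps^2=\frac{504\,r^6t^2(\log n)^2}{n^2}.
$$
As $n\ge16$, we have $(n-1)/504\ge n/24^2$, and (a) follows.

(b) Here we use the integrality conditions of Schwarzenberger. Assume that $t\le n^2/(120r^2)$ and let $\mu=t/r$. Since $\cE$ is semistable,
\begin{equation}\label{D-semistable}
D(\cE)=r\mu^2-\sum\beta_i^2=\sum y_i^2-\sum(x_i-\mu)^2.
\end{equation}
This number is positive by Corollary \ref{D-large}. Therefore Lemma \ref{nearly-real} gives
$$
|\beta_i-\mu|^2\le2\sum_l y_l^2\le32r^4t^2/n^2\le(n/20)^2.
$$
Hence there is an integer $j$ such that the numbers $\gamma_i=\beta_i+j$ satisfy $|\gamma_i+n/2|\le n/16$.

Let $n-r<v\le n$. Then $v\ge0.995\,n$, and the mean of $|\gamma_i+l|$ over $l=1,\ldots,v$ is at most
$$
\frac{n^2+1}{4v}+\frac n{16}\le0.315\,n.
$$
The inequality of the arithmetic and geometric means and $v!\ge(v/e)^v$ now show that $\bigl|\binom{\gamma_i+v}{v}\bigr|\le0.9^v<1/r$. By \eqref{RR} the sum of these $r$ binomial coefficients is an integer. So it is zero.

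Put $P(z)=\prod_{l=1}^{n-r+1}(z+l)$. The polynomials $\binom{z+v}{v}$ with $n-r<v\le n$ are the products of $P$ with polynomials of degrees $0,1,\ldots,r-1$. Thus $\sum_iP(\gamma_i)Q(\gamma_i)=0$ for every polynomial $Q$ of degree less than $r$. Choosing $Q$ to vanish at all but one of the distinct values of the $\gamma_i$, we see that $P(\gamma_i)=0$ for all $i$. In particular all $y_i$ vanish. Then \eqref{D-semistable} gives $D(\cE)\le0$, a contradiction.
\end{proof}

\section{The annihilators of the cohomology modules}

In order to apply Theorem \ref{c1-bound} we translate the $k$-Buchsbaum condition into a property that passes to suitable subbundles and quotients.

\begin{definition}
Let $\tau\ge0$ be an integer. A coherent sheaf $\cE$ on $\PP^n$ is {\it $\tau$-split} if for every form $f$ of degree $\tau$ the multiplication map $f:\cE\to\cE(\tau)$ factors through a direct sum of line bundles.
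\end{definition}

On the open set $f\ne0$ such a sheaf is a direct summand of a vector bundle. Hence a $\tau$-split sheaf is locally free.

\begin{lemma}\label{factor}
Let $\cE$ be a bundle on $\PP^n$ with $\fm^{k_i}\cdot H^i_*(\cE)=0$ for $0<i<n$. Then $\cE$ is $\tau$-split for $\tau=k_1+\cdots+k_{n-1}$.
\end{lemma}

\begin{proof}
The module $H^0_*(\cE)$ has depth at least two, so its projective dimension is at most $n-1$. Sheafifying a minimal free resolution we get exact sequences
$$
0\to\cE_{i+1}\to\cF_i\to\cE_i\to0\qquad(0\le i<n)
$$
where $\cF_i$ splits, $\cE_0=\cE$ and $\cE_n=0$. They induce exact sequences
$$
H^i_*(\cE^*\otimes\cF_i)\to H^i_*(\cE^*\otimes\cE_i)\to H^{i+1}_*(\cE^*\otimes\cE_{i+1}).
$$
For $0<i<n$ the module on the left is annihilated by $\fm^{k_{n-i}}$ due to Serre duality. Descending induction on $i$ shows that $\fm^\tau$ annihilates $H^1_*(\cE^*\otimes\cE_1)$. In particular, a form $f$ of degree $\tau$ annihilates the class of the extension with $i=0$. This means that $f:\cE\to\cE(\tau)$ lifts to $\cF_0(\tau)$.
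\end{proof}

\begin{lemma}\label{gaps}
Let $\cE$ be a $\tau$-split bundle with slopes $\sigma_1\le\cdots\le\sigma_r$. Then we have:
\begin{itemize}
\item[(a)] $\cE(\tau-\lceil\sigma_1\rceil)$ is globally generated.
\item[(b)] If $\sigma_{\rho+1}-\sigma_\rho>\tau$, then the sheaves $\cE'$ and $\cQ$ in \eqref{HN} are $\tau$-split.
\end{itemize}
\end{lemma}

\begin{proof}
Let $f$ be a form of degree $\tau$. We can write multiplication by $f$ as $\sum_\nu b_\nu a_\nu$ with non-zero maps
$$
a_\nu:\cE\to\cO(d_\nu),\qquad b_\nu:\cO(d_\nu)\to\cE(\tau).
$$

(a) Since $a_\nu\ne0$ we have $d_\nu\ge\lceil\sigma_1\rceil$. The maps $b_\nu$ are jointly surjective where $f\ne0$. As $f$ is arbitrary the claim follows.

(b) If $d_\nu<\sigma_{\rho+1}$, then $a_\nu$ vanishes on $\cE'$ and so factors through $\cQ$. Otherwise $d_\nu-\tau>\sigma_\rho$, so the composition of $b_\nu$ with $\cE(\tau)\to\cQ(\tau)$ is zero and $b_\nu$ maps into $\cE'(\tau)$. Therefore the terms of the first kind give a factorization of $f:\cQ\to\cQ(\tau)$, and those of the second kind give a factorization of $f:\cE'\to\cE'(\tau)$.
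\end{proof}

Now we can prove the main theorem. We state it in a form which allows a different exponent for each cohomology module.

\begin{theorem}\label{main}
Let $\cE$ be a bundle of rank $r$ on $\PP^n$ which does not split. Suppose that $\fm^{k_i}\cdot H^i_*(\cE)=0$ for $0<i<n$. Then we have:
\begin{itemize}
\item[(a)] $\displaystyle k_1+\cdots+k_{n-1}\ge\frac{n^{3/2}}{18\,r^5\log n}$.
\item[(b)] If $\cE$ is semistable and $n\ge100r^2$, then $\displaystyle k_1+\cdots+k_{n-1}>\frac{n^2}{120\,r^3}$.
\end{itemize}
\end{theorem}

\begin{proof}
By Lemma \ref{factor}, $\cE$ is $\tau$-split where $\tau=k_1+\cdots+k_{n-1}$.

(a) The asserted bound decreases with $r$. Thus we may replace $\cE$ by a bundle of least rank among the $\tau$-split bundles which do not split. Then $\sigma_{\rho+1}-\sigma_\rho\le\tau$ for all $\rho$. Indeed, otherwise Lemma \ref{gaps}(b) and the minimality of the rank would exhibit $\cE$ as an extension of two split bundles, and such an extension splits because $n\ge2$.

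By Lemma \ref{gaps}(a) the bundle $\cE(\tau-\lceil\sigma_1\rceil)$ is globally generated. Its first Chern class is at most
$$
\sum_{i=1}^r(\sigma_i-\sigma_1+\tau)\le\frac{r(r+1)}2\,\tau\le\frac34r^2\tau,
$$
where we used $r\ge2$. The claim follows from Theorem \ref{c1-bound}(a).

(b) If $\cE$ is semistable, then the globally generated bundle $\cE(\tau-\lceil\sigma_1\rceil)$ is semistable with first Chern class at most $r\tau$. Apply Theorem \ref{c1-bound}(b).
\end{proof}

\begin{corollary}\label{buchsbaum}
A $k$-Buchsbaum bundle of rank $r$ on $\PP^n$ splits if
$$
k\le\frac{\sqrt n}{18\,r^5\log n}.
$$
If it is semistable, it splits as soon as $n\ge100r^2$ and $k\le n/(120r^3)$.
\end{corollary}

\begin{remark}
(i) Some restriction on the rank is necessary. The Buchsbaum-Rim bundles $\mathcal B_k$ of \cite[Section 6]{MNP} have rank $n$, are $k$-Buchsbaum and do not split. For odd $n$ the null correlation bundles have rank $n-1$ and are $1$-Buchsbaum.

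(ii) The corollary allows the rank to grow with $n$. For fixed $k\geq 1$ it applies to all ranks up to a constant multiple of $n^{1/10}(\log n)^{-1/5}$.

(iii) Even the case $k=1$ is not a consequence of the structure theorem which describes Buchsbaum bundles as direct sums of twisted bundles of differential forms (cf.\ \cite{Chang}). Being $1$-Buchsbaum is a weaker condition, as the null correlation bundles show.
\end{remark}

\section{Some applications}

We conclude with some consequences for subschemes and for matrices. Following \cite{MNP}, a subscheme $X$ of projective space is called $k$-Buchsbaum if $\fm^k\cdot H^i_*(\cJ_X)=0$ for $1\le i\le\dim X$. Every smooth variety has this property for some $k$.
\bigskip

\noindent {\it $k$-Buchsbaum schemes of codimension two}
\medskip

The next result proves Hartshorne's conjecture on complete intersections in codimension two for each fixed $k$ in all large dimensions. The degree plays no role.

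\begin{corollary}
Let $X\subset\PP^n$, $n\ge6$, be a $k$-Buchsbaum subscheme of codimension two where $k\le\sqrt n/(576\log n)$. Suppose that one of the following conditions holds:
\begin{itemize}
\item[(a)] $X$ is a local complete intersection and $\omega_X\cong\cO_X(e)$ for some $e\in\ZZ$;
\item[(b)] $X$ is smooth and $K=\CC$.
\end{itemize}
Then $X$ is a complete intersection.
\end{corollary}

\begin{proof}
By the Barth-Larsen theorem (cf.\ \cite{Hartshorne}), (b) implies (a). In case (a) the Serre correspondence provides a bundle $\cE$ of rank two and an exact sequence
$$
0\to\cO\to\cE\to\cJ_X(e+n+1)\to0.
$$
For $1\le i\le n-2$ the modules $H^i_*(\cE)$ and $H^i_*(\cJ_X)$ agree up to a shift. Since $\cE^*$ is a twist of $\cE$, the module $H^{n-1}_*(\cE)$ is dual to a shift of $H^1_*(\cE)$. Hence $\cE$ is $k$-Buchsbaum. It splits by Corollary \ref{buchsbaum}.
\end{proof}
\medskip

\noindent {\it $k$-Buchsbaum schemes of small degree}
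\medskip

In arbitrary codimension we obtain a statement which applies in particular to multiple structures on linear spaces.

\begin{corollary}
Let $X\subset\PP^N$ be an equidimensional, locally Cohen-Macaulay subscheme of dimension $n$ and degree $r$, where $2\le n<N$. If $X$ is $k$-Buchsbaum for some $k\le\sqrt n/(18r^5\log n)$, then the ring $H^0_*(\cO_X)$ is Cohen-Macaulay.
\end{corollary}

\begin{proof}
A general linear projection $\pi:X\to\PP^n$ is finite and flat, so $\pi_*\cO_X$ is a bundle of rank $r$. For $0<i<n$ we have $H^i_*(\pi_*\cO_X)\cong H^{i+1}_*(\cJ_X)$. Thus this bundle is $k$-Buchsbaum, and it splits by Corollary \ref{buchsbaum}. Hence $H^0_*(\cO_X)$ is a finitely generated free module over the coordinate ring of $\PP^n$.
\end{proof}
\medskip

\noindent {\it Regularity and matrices of constant rank}
\medskip

Suppose that $\cE$ has rank $r$ and that $\cE(a)$ and $\cE^*(b)$ are globally generated. Their first Chern classes are non-negative and add up to $r(a+b)$. So $c_1(\cE(a))\le r(a+b)$, and Theorem \ref{c1-bound} has the following consequences.

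\begin{corollary}
Put $B=n^{3/2}/(24r^4\log n)$.
\begin{itemize}
\item[(a)] A bundle $\cE$ of rank $r$ on $\PP^n$ with $\reg\cE+\reg\cE^*<B$ splits.
\item[(b)] Let $\ffi$ be a $p\times q$ matrix of forms of degree $d<B$ which has rank $r$ at every point of $\PP^n$. Then $\ffi$ is the product of a $p\times r$ matrix and an $r\times q$ matrix of forms.
\end{itemize}
\end{corollary}

\begin{proof}
Claim (a) follows because $\cE(\reg\cE)$ and $\cE^*(\reg\cE^*)$ are globally generated. For (b) let $\cE$ be the image of $\ffi:\cO^q\to\cO(d)^p$. It is a subbundle of rank $r$ of $\cO(d)^p$, and both $\cE$ and $\cE^*(d)$ are globally generated. Thus $\cE$ splits. The maps $\cO^q\to\cE$ and $\cE\to\cO(d)^p$ give the two factors.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BVdV} W.\ Barth, A.\ Van de Ven, {\em A decomposability criterion for algebraic $2$-bundles on projective spaces}, Invent.\ Math. {\bf 25} (1974), 91--106.

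\bibitem{BR} C.\ Bertone, M.\ Roggero, {\em Splitting type, global sections and Chern classes for torsion free sheaves on $\PP^N$}, arXiv:0804.2985.

\bibitem{Chang} M.\ Chang, {\em Characterization of arithmetically Buchsbaum subschemes of codimension $2$ in $\PP^n$}, J.\ Differential Geom. {\bf 31} (1990), 323--341.

\bibitem{Coanda} I.\ Coand\u{a}, {\em Infinitely stably extendable vector bundles on projective spaces}, Arch.\ Math. {\bf 94} (2010), 539--545.

\bibitem{CT} I.\ Coand\u{a}, G.\ Trautmann, {\em The splitting criterion of Kempf and the Babylonian tower theorem}, Comm.\ Algebra {\bf 34} (2006), 2485--2488.

\bibitem{Donaldson} S.\ K.\ Donaldson, {\em Instantons and geometric invariant theory}, Comm.\ Math.\ Phys. {\bf 93} (1984), 453--460.

\bibitem{EF} G.\ Elencwajg, O.\ Forster, {\em Bounding cohomology groups of vector bundles on $\PP_n$}, Math.\ Ann. {\bf 246} (1980), 251--270.

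\bibitem{EG} Ph.\ Ellia, L.\ Gruson, {\em On the Buchsbaum index of rank two vector bundles on $\PP^3$}, arXiv:1503.02562.

\bibitem{ES} Ph.\ Ellia, A.\ Sarti, {\em On codimension two $k$-Buchsbaum subvarieties of $\PP^n$}, in: ``Commutative algebra and algebraic geometry'', Lecture Notes in Pure and Appl.\ Math. {\bf 206}, Dekker, 1999.

\bibitem{EvG} E.\ G.\ Evans, P.\ Griffith, {\em The syzygy problem}, Ann.\ of Math. {\bf 114} (1981), 323--333.

\bibitem{Flenner} H.\ Flenner, {\em Babylonian tower theorems on the punctured spectrum}, Math.\ Ann. {\bf 271} (1985), 153--160.

\bibitem{Fulton} W.\ Fulton, {\em ``Intersection theory''}, second edition, Springer-Verlag, 1998.

\bibitem{Hartshorne} R.\ Hartshorne, {\em Varieties of small codimension in projective space}, Bull.\ Amer.\ Math.\ Soc. {\bf 80} (1974), 1017--1032.

\bibitem{HS} A.\ Holme, M.\ Schneider, {\em A computer aided approach to codimension $2$ subvarieties of $\PP_n$, $n\ge6$}, J.\ Reine Angew.\ Math. {\bf 357} (1985), 205--220.

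\bibitem{Horrocks} G.\ Horrocks, {\em Vector bundles on the punctured spectrum of a local ring}, Proc.\ London Math.\ Soc. {\bf 14} (1964), 689--713.

\bibitem{JM} M.\ Jardim, S.\ Marchesi, {\em $p$-Buchsbaum rank $2$ bundles on the projective space}, arXiv:1309.0447.

\bibitem{Langer} A.\ Langer, {\em Semistable sheaves in positive characteristic}, Ann.\ of Math. {\bf 159} (2004), 251--276.

\bibitem{Lazarsfeld} R.\ Lazarsfeld, {\em ``Positivity in algebraic geometry II''}, Springer-Verlag, 2004.

\bibitem{MNP} J.\ C.\ Migliore, U.\ Nagel, C.\ Peterson, {\em Buchsbaum-Rim sheaves and their multiple sections}, J.\ Algebra {\bf 219} (1999), 378--420.

\bibitem{Miyazaki} C.\ Miyazaki, {\em Syzygy theoretic approach to Horrocks-type criteria for vector bundles}, arXiv:2403.17625.

\bibitem{KPR} N.\ Mohan Kumar, C.\ Peterson, A.\ P.\ Rao, {\em Monads on projective spaces}, Manuscripta Math. {\bf 112} (2003), 183--189.

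\bibitem{KR} N.\ Mohan Kumar, A.\ P.\ Rao, {\em Buchsbaum bundles on $\PP^n$}, J.\ Pure Appl.\ Algebra {\bf 152} (2000), 195--199.

\bibitem{OSS} C.\ Okonek, M.\ Schneider, H.\ Spindler, {\em ``Vector bundles on complex projective spaces''}, Birkh\"auser, 1980.

\bibitem{Sato} E.\ Sato, {\em On the decomposability of infinitely extendable vector bundles on projective spaces and Grassmann varieties}, J.\ Math.\ Kyoto Univ. {\bf 17} (1977), 127--150.

\bibitem{Schoenberg} I.\ J.\ Schoenberg, {\em On the zeros of the generating functions of multiply positive sequences and functions}, Ann.\ of Math. {\bf 62} (1955), 447--471.

\bibitem{Turan} P.\ Tur\'an, {\em ``On a new method of analysis and its applications''}, Wiley, 1984.

\bibitem{Tyurin} A.\ N.\ Tyurin, {\em Finite dimensional vector bundles over infinite varieties}, Math.\ USSR Izv. {\bf 10} (1976), 1187--1204.

\end{thebibliography}
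\end{document}
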